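\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand\Z{{\mathbb Z}}
\newcommand\E{{\mathbb E}}
\newcommand\PP{{\mathbb P}}
\newcommand\eps{\varepsilon}
\newcommand\half{\tfrac12}
\newcommand\Tr{{\rm Tr}\,}
\newcommand\up{\uparrow}
\newcommand\dn{\downarrow}
\newcommand\cE{{\mathcal E}}
\newcommand\cU{{\mathcal U}}
\newcommand\sP{{\mathsf P}}
\newtheorem{thm}{THEOREM}
\newtheorem{lem}{LEMMA}

\begin{document}

\title{\bf Superconductivity in the two-dimensional attractive Hubbard model
with a random potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the ground state of the two-dimensional Hubbard model with strong
on-site attraction has off-diagonal long range order, provided the hopping has a
sufficiently large finite range. A bounded random potential is allowed, and the
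only condition on its law is that the associated BCS gap equations have a nonzero
solution. This covers the clean model throughout the band of pair states, as well
as disorder whose strength is an arbitrarily large multiple of the width of that
band. In three dimensions the order persists at positive temperature.
\end{abstract}

\section{Introduction}

The ground state energy of a dilute Fermi gas is now known with considerable
precision. The leading effect of a repulsive interaction was found in \cite{LSS}
for the continuum and in \cite{A,SY} for the Hubbard model, and the Huang--Yang
correction was established in \cite{GHNS}. The work on the lattice is tied to
Lieb's questions \cite{L93} about the kinds of order that the Hubbard model can
have. Energy asymptotics can show that an order parameter is small, as they do
for the magnetization in \cite{A}. They do not show that a continuous symmetry is
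broken.

For attractive coupling the expected order is superconductivity. In Yang's
formulation \cite{Y}, this means that
\begin{equation}\label{odlro}
\frac1{|\Lambda|^2}\sum_{x,y\in\Lambda}
\big\langle c^\dagger_{x\up}c^\dagger_{x\dn}c_{y\dn}c_{y\up}\big\rangle\ \geq\ c>0
\end{equation}
uniformly in the volume. The first problem in \cite{L93} asks for which fillings
the attractive model has long range order. Shen and Qiu \cite{SQ} proved
(\ref{odlro}) on bipartite lattices whose two sublattices have different
densities, and which therefore have a flat band; see also \cite{GKY}. Other
proofs need a pair hopping term in the Hamiltonian \cite{MC,Ko}. For spin models
of the kind that arise at infinite coupling, order is known at half filling by
reflection positivity \cite{DLS,KLS}, a method that tolerates neither doping nor
disorder. We know of no published proof of (\ref{odlro}) for a Hubbard model on a
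Bravais lattice.

Two dimensions are particularly delicate. There (\ref{odlro}) fails at every
positive temperature \cite{KT}, and a random potential is expected to localize
all one-particle states. Following Anderson's theory of dirty superconductors
\cite{An}, Ma and Lee \cite{ML} argued that the ground state can be
superconducting nevertheless. We prove this for strong attraction and spread-out
hopping.

\subsection{Model and Main Result}

Let $\Lambda=(\Z/L\Z)^d$ with $d=2$ or $3$. The range $R$ of the hopping is a
multiple of $9$, and $L$ is a multiple of $R$. For $x\neq y$ put
$$
J_{xy}=R^{-d}\prod_{i=1}^d\big(1-|x^i-y^i|/R\big)_+\,,\qquad
t_{xy}=\sqrt{UJ_{xy}/2}\,,
$$
and let $J_{xx}=t_{xx}=0$. The Hamiltonian on Fock space is
\begin{equation}\label{H}
H=-\sum_{x,y,\sigma}t_{xy}c^\dagger_{x\sigma}c_{y\sigma}
-U\sum_x(n_{x\up}-\half)(n_{x\dn}-\half)
-\half\sum_x\mu_x(n_{x\up}+n_{x\dn}-1)\,,
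\end{equation}
with $U>0$. The normalization of $t_{xy}$ is a choice of energy unit. It makes
$2\sum_yt_{xy}^2/U$, which is the scale of the kinetic energy of a bound pair,
equal to $1-R^{-d}$. Strong coupling corresponds to large $U$. We write
$\langle\,\cdot\,\rangle_\beta$ for the Gibbs state of $H$, and
$\langle\,\cdot\,\rangle_\infty$ for its limit as $\beta\to\infty$, the normalized
projection onto the ground states.

The $\mu_x$ are independent, identically distributed and bounded; they may be
constant. For real $\lambda,\Delta$ let $\xi_x=\mu_x-2\lambda$ and
$\cE_x=(\xi_x^2+4\Delta^2)^{1/2}$. The BCS gap equations at strong coupling
(cf.\ \cite{ML,MRR}) are
\begin{equation}\label{gap}
\E\big[1/\cE_x\big]=1\,,\qquad \E\big[\xi_x/\cE_x\big]=2\lambda\,.
\end{equation}

\begin{thm}\label{thm1}
Assume that (\ref{gap}) has a solution with $\Delta>0$. There are $\beta_0$ and
$R_0$, depending only on the law of $\mu_x$, such that for every $R\geq R_0$ and
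every $U\geq U_0(R)$ there is a $c>0$ with the following property. With
probability tending to one as $L\to\infty$, the bound (\ref{odlro}) holds for
$\langle\,\cdot\,\rangle_\beta$
\begin{itemize}
\item[(i)] for all $L\leq\beta\leq\infty$, in particular in the ground state, if $d=2$;
\item[(ii)] for all $\beta_0\leq\beta\leq\infty$ if $d=3$.
\end{itemize}
\end{thm}

If $\mu_x\equiv\mu$, then (\ref{gap}) gives $\lambda=\mu/4$ and
$4\Delta^2=1-\mu^2/4$. The theorem thus applies for all $|\mu|<2$. In mean field
theory the density is $1+\mu/2$, so this interval corresponds to all fillings
between the empty and the full lattice.

The theorem also applies if $\mu_x$ is uniformly distributed on $[\mu-W,\mu+W]$,
for \emph{every} $W>0$ and $|\mu|<1+W$. Indeed, the second equation in
(\ref{gap}) determines $\lambda$ as a continuous function of $\Delta>0$. As
$\Delta\to0$, $2\lambda$ tends to $\mu/(1+W)$, an interior point of the support.
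Hence $\E[1/\cE_x]$ diverges in this limit, while it tends to zero as
$\Delta\to\infty$.

The parameters $R$ and $U$ are fixed when $L\to\infty$, but they have to be large.
We do not treat nearest neighbor hopping, and we make no attempt to estimate $c$.

The proof starts from the positivity behind Lieb's theorem \cite{L89}, in the form
of a continuous time determinant expansion as in \cite{RHJ}. This gives a
probability measure on \emph{records} of the occupation numbers at random times.
We add one unit of current to a record along a random path, average over paths,
and bound the second moment of the resulting density. Such averages over paths
with few intersections go back to \cite{BPP} and were used in \cite{AM,PS,GS}.
They were recently combined with exchanges of particle trajectories to prove
Bose--Einstein condensation for hard spheres \cite{O1,O2}, and these two papers
are the closest to ours in method.

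For fermions there is a further obstacle. The weight of a record is the square of
a determinant. It depends nonlocally on the record, and it can be arbitrarily
small because of cancellations. We deal with this by a multiscale analysis in the
spirit of \cite{FS,DK}. The Wegner estimate is replaced by the fact that the
squared minors of the Green's function average to correlation functions of $H$,
which are at most one. A second difficulty is that adding a current changes the
set of places through which a current can pass. For this reason we construct a
measure on paths that depends on its environment in a Lipschitz way.

Section~2 introduces the records. Section~3 contains five lemmas. The first three
show that the weights are essentially those of a gas of hard core bosons, outside
a sparse set. The fourth, which is the only one to use (\ref{gap}), shows that
these bosons hop frequently, and the fifth provides the paths. They are combined
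in Section~4.

\section{Preliminaries}

\subsection{Notation}

Put $\nu=U/2=\eps^{-2}$, so that $t_{xy}^2=\nu J_{xy}$. Let $a=1/100$ and
$h=\eps^{2-a}$. We write $x\sim y$ if $J_{xy}>0$, and call such a pair a bond.
Until the end of Section~4, $\beta$ is finite and, unless we say otherwise, the
$\mu_x$ are fixed.

Divide $\Lambda$ into \emph{cubes} of side $\ell=R/3$. Divide the time circle
$[0,\beta)$ into \emph{slabs} of length $\tau$, whose number is divisible by
three, and each slab into \emph{slots} of length $\eps$. (These lengths have to be
adjusted by a factor of at most $2$ to fit. This only changes constants, and we
ignore it.) A \emph{block} is a cube times a slab. Distances between cubes or
blocks are measured in the maximum norm, with adjacent ones at distance $1$, and
$B(u,r)$ is the union of the blocks within distance $r$ of the block $u$. The ends
of a bond lie in cubes at distance at most $3$. If $x\neq y$ lie in the same cube
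or in cubes with a common face, then $c\ell^{-d}\leq J_{xy}\leq\ell^{-d}$.

The parameters are chosen in the following order. First come $K$, $\theta$ and
$\beta_0\geq1$, which are fixed in Section~\ref{sec:four}. Next, $M$ is a large
absolute constant, and $r_0$ is a power of $M$ that is large compared with $K$ and
$M$. We put $r_k=r_0M^k$. Then $\tau\leq(100r_0)^{-1}$ is taken small, then $\ell$
large, and finally $\eps$ small. In Section~3, constants $C,c$ do not depend on
$\tau,\ell,\eps$ unless indicated by a subscript. The symbols $O(\cdot)$ and
$o(1)$ refer to $\eps\to0$ with the other parameters fixed. All estimates are
uniform in $L$, in $\beta\geq\beta_0$ and in the values of the $\mu_x$.

A family of events $E_u$, indexed by blocks, is \emph{$p$-rare} if
$\PP(\bigcap_{u\in S}E_u)\leq p^{|S|}$ for all sets $S$. Suppose this is known
only for sets whose points are more than a fixed distance apart. Passing to a
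subset shows that the family is $p'$-rare, where $p'\to0$ as $p\to0$. In the same
sense, rareness is preserved by unions of boundedly many families and by passing
to neighborhoods of fixed radius.

\subsection{Records}

Write the Fock space as $\mathcal F\otimes\mathcal F$, with one factor for each
spin. After adding a constant,
$$
H=H_1\otimes1+1\otimes H_1+\nu\sum_x(n_{x\up}-n_{x\dn})^2\,,
$$
where $H_1=-\sum k_{xy}c^\dagger_xc_y+\frac14\sum\mu_x$ and
$k_{xy}=t_{xy}+\half\mu_x\delta_{xy}$. Let $Z=\Tr e^{-\beta H}$ and
$b_x=c_x\otimes c_x$. Then $b_x^\dagger b_y$ is the operator in (\ref{odlro}).

We use two standard inequalities. If $H(s)$ is self-adjoint and piecewise
constant, and the $O_i$ are inserted at given times in the time ordered product
$\mathcal T$, then H\"older's inequality for Schatten norms gives
\begin{equation}\label{holder}
\Big|\Tr\mathcal T\Big[e^{-\int_0^\beta H(s)ds}\prod_iO_i\Big]\Big|
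\leq\prod_i\|O_i\|\;\exp\Big(\frac1\beta\int_0^\beta\log\Tr e^{-\beta H(s)}ds\Big).
\end{equation}
By the Peierls--Bogoliubov inequality, $\Tr e^{-\beta H}$ does not increase if we
partition $\Lambda$ and remove all hopping between different parts. The reason is
that the removed terms have zero expectation in the decoupled Gibbs state.

Place a Poisson process of intensity $\nu$ on each circle $\{x\}\times[0,\beta)$.
The intervals between consecutive points are called \emph{cells}. A \emph{record}
$\omega$ consists of the points, together with a value $0$ or $1$ at each end of
each cell. At a point on the circle of $x$ we insert $1-n_x$, $n_x$, $c_x^\dagger$
or $c_x$ if the values just before and just after it are $(0,0)$, $(1,1)$, $(0,1)$
or $(1,0)$, respectively. In the last two cases the point is a \emph{source} or a
\emph{sink}; both are called \emph{charges}. Let $A(\omega)$ be the trace on
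$\mathcal F$ of the time ordered product of these insertions, with the evolution
$e^{-sH_1}$ between them. It is real, and we put
$$
w(\omega)=A(\omega)^2/Z\,.
$$
We write $\int d\omega$ for the expectation over the points and the sum over the
values.

Since $1-(n_{x\up}-n_{x\dn})^2=n_x\otimes n_x+(1-n_x)\otimes(1-n_x)$, the Dyson
expansion shows that $w(\omega)d\omega$ is a probability measure $\PP$ on the
records without charges. It also shows that the records whose only charges are a
source in $X$ and a sink in $X'$ have total weight
\begin{equation}\label{two}
\nu^2\int_{(x,s)\in X}\int_{(y,s')\in X'}
\big\langle\mathcal T\,b_x^\dagger(s)b_y(s')\big\rangle_\beta\,,
\end{equation}
and similarly for more charges. Integrals over space-time include the sum over
sites. These correlation functions are therefore nonnegative. By (\ref{holder})
they are at most one.

\subsection{The Green's Function}

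For a record $\omega$, let $D$ act on functions $\psi_x(s)$ by
$D\psi=\partial_s\psi-k\psi$ inside the cells. Its domain consists of the
antiperiodic functions that are $H^1$ on each cell and satisfy
\begin{equation}\label{bc}
\psi=0\ \text{ at initial ends with value $0$ and at final ends with value $1$.}
\end{equation}
Suppose $A(\omega)\neq0$. For space-time points $z,z'$, let $A(\omega)G(z,z')$ be
the trace with $c$ inserted at $z$ and $c^\dagger$ at $z'$, with the usual sign of
fermionic time ordering. As a function of $z$, $G$ solves $\partial_sG=kG$, obeys
(\ref{bc}), and has a unit jump at $z'$. As a function of $z'$ it solves the
adjoint problem. Hence $G$ is the kernel of $D^{-1}$.

The insertions are products of creation and annihilation operators and $H_1$ is
quadratic, so Wick's rule applies. Inserting $c$ at $z_1,\dots,z_m$ and
$c^\dagger$ at $z_1',\dots,z_m'$ multiplies $A$ by $\pm\det G(z_i,z_j')$.
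Together with (\ref{holder}), this gives
\begin{equation}\label{minor}
\int\big|\det\big[G(z_i,z_j')\big]_{i,j\leq m}\big|^2\,d\PP\leq1\,.
\end{equation}

\section{Auxiliary Lemmas}

\subsection{Lemma One}

A cell is a \emph{departure} if its initial and final values are $(1,0)$, and an
\emph{arrival} if they are $(0,1)$. A \emph{hop} from $x$ to $y\sim x$ consists of
a departure $I$ at $x$ and an arrival $I'$ at $y$ with $|I\cap I'|\geq\eps^{2+a}$.
The \emph{date} of a departure, and of its hop, is the slot in which it begins.
The weight of the hop is $w_0=(\int_{I\cap I'}t_{xy}\,ds)^2$.

A block is \emph{regular} if the following two conditions hold.
\begin{itemize}
\item[(R1)] All cells meeting the block have length at most $h$. For each of its
sites $x$ and each of its slots, the number of points lies between $\nu\eps/2$ and
$2\nu\eps$. For each $y\sim x$, the sum of $|I\cap I'|^2$ over the cells $I$ at
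$x$ beginning in the slot and the cells $I'$ at $y$ differs from $\eps/\nu$ by at
most $\eps^{1+a}/\nu$. The same is true if the terms with $|I\cap I'|<\eps^{2+a}$
are omitted.
\item[(R2)] Every departure or arrival meeting the block belongs to exactly one
hop. The date of every such departure is at least $\eps^{1/2}$ away from the dates
of all other departures in cubes within distance $10r_0$.
\end{itemize}
By (R1), the possible hops with a given oriented bond and date have total weight
\begin{equation}\label{Y}
\sum w_0=(1+o(1))\,J_{xy}\,\eps\,.
\end{equation}

\begin{lem}\label{lem1}
The events that a block is irregular are $p$-rare, with $p\to0$ as $\eps\to0$.
\end{lem}

\begin{proof}
Let $X$ be a finite union of sets of the form (sites)$\times$(time interval), and
let $E$ be an event determined by the record in $X$. Expand $A$ in the hopping
terms that touch $X$, and in the occupation numbers at the beginning of each
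interval. Each term is a history $\zeta$ of the occupation numbers in $X$. It
vanishes unless the values of the record in $X$ agree with $\zeta$, and otherwise
it equals a product of factors $t_{xy}$ times a function $A_\zeta$ of the record
outside $X$.

The integral of $A_\zeta^2$ is a trace on $\mathcal F\otimes\mathcal F$ with
insertions of norm at most one, in which the hopping terms touching $X$ have been
removed. The interaction in $X$ can be restored, since both spins follow $\zeta$
there. By (\ref{holder}) and the Peierls--Bogoliubov inequality, the integral is at
most $Z$. Minkowski's inequality now gives
\begin{equation}\label{mink}
\PP(E)^{1/2}\leq\int d\zeta\,\Big(\prod_{\rm jumps}t_{xy}\Big)\,P_\zeta(E)^{1/2}\,,
\end{equation}
where $P_\zeta$ is the Poisson law, with the values read off from $\zeta$. For far
apart sets the right side factorizes. So it suffices to cover the irregularity of
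a block by events for which the squares of the right side have a small sum.

A violation of (R1) is visible in the $2h$-neighborhood of a slot, on the sites
near the block. For this $X$ we have $\int d\zeta\prod t=O(1)$. The sum in (R1)
involves the squared gaps of a Poisson process of intensity $2\nu$, about
$2/\eps$ of them. Standard concentration bounds show that
$P_\zeta(E)=O(\eps^{100})$.

For (R2) we may now assume that all nearby cells are shorter than $h$. We use time
intervals of length $10h$, on the sites within $2R$ of a given site. A block is
covered by $O(1/h)$ such sets, and the histories with at least two jumps contribute
$O(h^2/\eps^2)$ to (\ref{mink}).

Suppose a departure or an arrival does not belong to exactly one hop. Then either
the surrounding history has at least two jumps, or it has one jump, which lies in
a gap of length less than $\eps^{2+a}$ between the points at its two sites. The
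latter has $P_\zeta$-probability $O(\eps^{2a})$. The right side of (\ref{mink}) is
thus $O(\eps)$, and the sum of the squares is $O(\eps^2/h)=O(\eps^a)$.

Two departures with nearby dates require two jumps in a pair of such sets. There
are $O(\eps^{1/2}/h^2)$ pairs, each contributing $O(h^4/\eps^4)$. Their sum is
$O(\eps^{1/2-2a})$.
\end{proof}

\subsection{Lemma Two}

A block $u$ is \emph{$k$-resonant} if there is a $\phi\neq0$ in the domain of $D$,
supported in $B(u,20r_k)$, with $\|D\phi\|_2\leq\eps^{\sqrt{r_k}}\|\phi\|_2$. It
is \emph{$0$-bad} if $B(u,r_0)$ contains an irregular block. It is
\emph{$(k+1)$-bad} if $B(u,r_{k+1})$ contains either two $k$-bad blocks at
distance greater than $5r_k$, or a $k$-bad block that is $k$-resonant.

A block is \emph{free} if for every $k$ its distance to all $k$-bad blocks exceeds
$100r_k$. It is \emph{accessible} if these distances exceed $50r_k$.

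Later some blocks will be \emph{marked}. We define \emph{$k$-bad$^*$} blocks by
the same recursion, treating marked blocks like irregular ones. Clearly $k$-bad
blocks are $k$-bad$^*$.

\begin{lem}\label{lem2}
(a) If the marked blocks are $p$-rare with $p$ small enough, then
$\PP(u\text{ is $k$-bad}^*)\leq r_k^{-20}$ for all $k$.

(b) Let $\omega$ be any record, possibly with charges, for which $u$ is accessible.
Then $D$ is injective. If $A(\omega)\neq0$ and $z,z'\in B(u,r_0/2+1)$, then
$|G(z,z')|\leq\eps^{-3\sqrt{r_1}}$. If $\tilde\omega$ is a second such record that
agrees with $\omega$ in $B(u,3r_k)$, then
\begin{equation}\label{Gdiff}
|G(z,z')-\tilde G(z,z')|\leq\eps^{\,r_k^{0.9}-3\sqrt{r_{k+1}}}\,.
\end{equation}
Part (b) remains true if the entries of $k$ are multiplied by time dependent
factors in $[\theta,1]$.
\end{lem}

\begin{proof}
(a) Suppose that $m$ blocks at mutual distances greater than $50r_k$ are
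$k$-resonant, with normalized functions $\phi_i$. Put $f_i=D\phi_i/\|D\phi_i\|_2$.
The matrix $\langle\phi_i,Gf_j\rangle$ is diagonal, with determinant at least
$\eps^{-m\sqrt{r_k}}$. This determinant is the integral of $\det G(z_i,z_j')$
against $\prod_i\overline{\phi_i(z_i)}f_i(z_i')$. By Schwarz's inequality and
(\ref{minor}), the probability of the event is at most $\rho_k^m$, with
$\rho_k=\eps^{2\sqrt{r_k}}(C\ell^dr_k^4)^2$.

We show by induction that $m$ blocks at mutual distances greater than $5r_k$ are
all $k$-bad$^*$ with probability at most $r_k^{-20m}$. For $k=0$ this follows from
Lemma~\ref{lem1}. At level $k+1$, suppose that $m_1$ of the blocks satisfy the
first alternative in the definition and the other $m_2$ satisfy the second. Summing
over the positions of the blocks responsible for this, we bound the probability by
$\min\{p_1^{m_1},p_2^{m_2}\}\leq p_1^{3m_1/4}p_2^{m_2/4}$, where
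$p_1=(3r_{k+1})^8r_k^{-40}$ and $p_2=(3r_{k+1})^4\rho_k$. The claim follows, since
$p_1^{3/4}+p_2^{1/4}\leq r_{k+1}^{-20}$ for large $r_0$ and small $\eps$.

(b) Write $\|\cdot\|_X$ for the $L^2$ norm on $X$. We first prove that if $v$ is
not $k$-bad, then every $\psi$ in the domain satisfies
\begin{equation}\label{Pk}
\|\psi\|_v\leq\eps^{-2\sqrt{r_k}}\|D\psi\|_{B(v,r_k)}
+\eps^{\,r_k^{0.9}}\max_{v'\subset B(v,r_k)}\|\psi\|_{v'}\,.
\end{equation}

Assume that all blocks in $B=B(v,20)$ are regular. Put $f=D\psi$ and
$S=\sup_B|\psi|$. On a cell near $v$, the oscillation of $\psi$ is at most
$$
\rho=\sqrt h\,\|f\|_B+O(h/\eps)\,S\,.
$$
By (\ref{bc}), $\rho$ also bounds $|\psi|$, unless the cell is a departure. For a
departure $I$, let $I'$ be the arrival of its hop. Since $\psi$ vanishes at both
ends of $I'$, we have $\int_{I'}(f+k\psi)=0$. By (R2), no departure other than $I$
contributes to this integral. As $|I\cap I'|\geq\eps^{2+a}$, it follows that
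$\sup_I|\psi|=O(\eps^{-1-a})\big(\sqrt h\|f\|_B+\rho h/\eps\big)$. Hence
\begin{equation}\label{loc}
\sup_v|\psi|\leq\eps^{-1}\|f\|_B+\eps^{1/2}\sup_B|\psi|\,,\qquad
\sup_v|\psi|\leq\eps^{-2}\big(\|f\|_B+\|\psi\|_B\big)\,.
\end{equation}
For the second bound we have estimated $\int|k\psi|$ by Schwarz's inequality
instead. Iterating the first bound $\lfloor r_0/20\rfloor-1$ times and then using
the second gives (\ref{Pk}) for $k=0$.

Now let $v$ not be $(k+1)$-bad. The $k$-bad blocks in $B(v,r_{k+1})$, if there are
any, lie within $5r_k$ of a block $v_0$ that is not $k$-resonant. Multiply $\psi$
by a cutoff which equals one on $B(v_0,10r_k)$ and vanishes outside
$B(v_0,10r_k+2)$. Its commutator with $D$ has norm at most $\eps^{-2}$ and is
supported in a thin layer. We apply non-resonance to the product, and then
(\ref{Pk}) to the blocks of the layer. For $v'\subset B(v_0,5r_k)$ we obtain
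\begin{equation}\label{jump}
\|\psi\|_{v'}\leq\eps^{-4\sqrt{r_k}}\|D\psi\|_{B(v_0,12r_k)}
+\half\max_{v''\subset B(v_0,12r_k)}\|\psi\|_{v''}\,.
\end{equation}
Starting at $v$, we apply (\ref{jump}) at $k$-bad blocks and (\ref{Pk}) at the
others, each time moving to the block at which the maximum is attained. We stop on
leaving $B(v,r_{k+1}-20r_k)$. If this never happens, the remainder tends to zero.
Otherwise (\ref{Pk}) has been used at least $M-37\geq M^{0.9}$ times. The terms
containing $D\psi$ are bounded by a geometric series. This proves (\ref{Pk}) for
$k+1$.

Let $u$ be accessible. Then no block in $B(u,2r_j)$ is $(j+1)$-bad, for any $j$.
Applying (\ref{Pk}) at the levels $k+1,k+2,\dots$ in turn gives
\begin{equation}\label{glob}
\max_{v\subset B(u,2r_k)}\|\psi\|_v\leq2\eps^{-2\sqrt{r_{k+1}}}\|D\psi\|_2\,.
\end{equation}
In particular $D$ is injective.

Finally, write $G(\cdot,z')=\phi-Gf$. Here $\phi$ is supported on the cell of $z'$,
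is piecewise linear, has a unit jump at $z'$ and satisfies (\ref{bc}), and
$f=(\partial_s-k)\phi$ away from the jump. We can take $\phi$ piecewise constant
unless the cell is an arrival, in which case its length is at least $\eps^{2+a}$.
Thus $\|f\|_2\leq\eps^{-2}$, and the bound on $G$ follows from (\ref{glob}) and
(\ref{loc}). The difference $G(\cdot,z')-\tilde G(\cdot,z')$ satisfies (\ref{bc})
and $D\psi=0$ in $B(u,2r_k)$. To get (\ref{Gdiff}) we apply (\ref{Pk}) to it,
bound the maximum by (\ref{glob}) for each record, and use (\ref{loc}).
\end{proof}

\subsection{Lemma Three}

From now on, all records have at most $100$ charges per block. A \emph{local
change} at $u$ is one of the following two operations, performed inside
$B(u,r_0/2)$.
\begin{itemize}
\item[(I)] Values are changed in such a way that all regular blocks remain regular.
\item[(II)] During some slabs, $t_{xy}$ on some bonds and $\mu_x$ on some sites
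are multiplied by $\theta$. (The normalization $Z$ in $w$ is kept.)
\end{itemize}
Let $\eta_x(s)$ be the initial value of the cell containing $(x,s)$, and define
$$
\Phi(\omega)=\int ds\Big[\sum_{\rm bonds}\frac{t_{xy}^2}\nu\,1_{\eta_x\neq\eta_y}
+\sum_x\mu_x(\eta_x-\half)\Big],\qquad
\mathcal L(\omega)=\Phi(\omega)+\sum_{\rm hops}\log w_0\,.
$$

\begin{lem}\label{lem3}
Let $u$ be accessible for $\omega$, let $w(\omega)>0$, and let $\omega'$ arise from
$\omega$ by a local change at $u$. Then $\omega'$ has the same $k$-bad blocks as
$\omega$ for all $k$, $w(\omega')>0$, and
\begin{equation}\label{ratio}
\log\frac{w(\omega')}{w(\omega)}=\mathcal L(\omega')-\mathcal L(\omega)+o(1)\,.
\end{equation}
Let $\tilde\omega$ be a second such record that agrees with $\omega$ in $B(u,r)$,
$r\geq3r_0$, and let $\tilde\omega'$ arise from it by the same local change. Then
\begin{equation}\label{far}
\Big|\log\frac{w(\omega')}{w(\omega)}-\log\frac{w(\tilde\omega')}{w(\tilde\omega)}\Big|
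\leq\eps^{\sqrt r}\,.
\end{equation}
\end{lem}

\begin{proof}
The set of irregular blocks is unchanged. Resonance is only tested within $20r_k$
of $k$-bad blocks, where nothing is changed. The first claim follows by induction
on $k$.

Consider a change of type (I). Flipping the value at one end of a cell either
removes one of the conditions (\ref{bc}) or adds one. It amounts to inserting
$c^\dagger$ or $c$, respectively, at that end. Since hops pair departures with
arrivals, as many conditions are removed, at points $z'_j$, as are added, at points
$z_i$. Their number is $O(\eps^{-2})$. Thus $A(\omega')=\pm A(\omega)\det\mathsf G$,
where $\mathsf G_{ij}=G(z_i,z_j')$.

The functions $G(\cdot,z_j')$ are a basis for the solutions of
$\partial_s\psi=k\psi$ that obey the conditions common to both records. Up to
signs, $\mathsf G$ maps the values of such a solution at the $z_j'$ to its values
at the $z_i$. It is invertible, because the operator $D'$ of $\omega'$ is injective
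by Lemma~\ref{lem2}. Hence $A(\omega')\neq0$, and the entries of $\mathsf G^{-1}$
are, up to signs, values of the Green's function of $\omega'$. The left side of
(\ref{far}) is $2|\log|\det(1+\mathsf G^{-1}(\tilde{\mathsf G}-\mathsf G))||$.
Lemma~\ref{lem2}(b), with $3r_k\leq r<3r_{k+1}$, bounds this by
$\eps^{\,r_k^{0.9}-7\sqrt{r_{k+1}}}\leq\eps^{\sqrt r}$.

For a change of type (II), interpolate linearly between the old and the new
coefficients. Up to a constant that does not depend on the record, the derivative
of $\log|A|$ is an integral of $G$ at equal times over the changed region, with
coefficients $O(1/\eps)$. The bounds of Lemma~\ref{lem2}(b) show that $A$ does not
vanish along the way and that (\ref{far}) holds.

To prove (\ref{ratio}) we use a particular $\tilde\omega$. Set all coefficients of
$H_1$ to zero outside $B(u,4r_0)$. Keep the hops whose cells lie inside this ball,
and give every other cell meeting the ball its initial value at both ends. Give all
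remaining cells the values $(0,0)$, subdividing them if they are longer than $h$.
The bounds (\ref{loc}) then hold at every block. So the proofs of
Lemma~\ref{lem2}(b) and (\ref{far}) apply to $\tilde\omega$, with no bad blocks,
and it suffices to show that
\begin{equation}\label{expl}
\log A(\tilde\omega)^2=\mathcal L(\tilde\omega)+o(1)\,,
\end{equation}
and likewise for $\tilde\omega'$.

This is a problem on $O(1)$ sites and a time interval of length $O(1)$. All its
hops are separated in time by about $\eps^{1/2}$ or more, so there are
$O(\eps^{-1/2})$ hops and charges. Expand $A(\tilde\omega)$ in the hopping. The
terms are histories $\zeta(s)$ that agree with the record at the ends of all cells.
Call the union of the two cells of a hop a \emph{critical} interval. Call a time
\emph{quiet} if it is not critical and $\zeta(s)=\eta(s)$. The maximal intervals of
times that are not quiet are \emph{excursions}. Apart from a common sign and the
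common factor $\exp(\half\int\sum_x\mu_x(\eta_x-\half))$, the weight of a history
is a product over its excursions.

A disagreement between $\zeta$ and $\eta$ cannot outlast a cell. Hence consecutive
jumps of an excursion are at most $4h$ apart, and the excursions with $j$ jumps
that start in an interval of length $h$ have total absolute weight
$O(h/\eps)^j$. The only excursions with one jump are the hops of the record, with
weights $\pm\sqrt{w_0}\,(1+O(h))$. We factor these out. What remains is a gas of
disjoint intervals, whose polymers are the excursions with $j\geq2$ jumps. The
activity $y$ of a polymer is its weight divided by those of the hops it replaces.

Each division costs a factor $O(\eps^{-1-a})$, and a polymer containing several
critical intervals needs more than $1/\eps$ jumps between any two of them.
Consequently $\sum|y|e^j=O(\eps^{-a})$, and the part of this sum coming from the
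polymers that meet a given polymer with $j'$ jumps is at most $\delta j'$, with
$\delta=O(\eps^{1-3a})$. Under this condition the cluster expansion \cite{KP}
converges, and the logarithm of the partition function of the gas is
$\sum y+O(\delta\sum|y|e^j)=\sum y+o(1)$.

The polymers that contain a critical interval contribute $O(\eps^{1/2-3a})$ to
$\sum y$, and the others with $j\geq3$ contribute $O(\eps^{1-2a})$. The remaining
ones consist of a jump across a bond with $\eta_x\neq\eta_y$ and the jump back,
both within the intersection $I\cap I'$ of two cells. They have positive sign and
total weight $\half t_{xy}^2|I\cap I'|^2(1+O(h))$. By (R1), their sum is
$\half\int\sum\nu^{-1}t_{xy}^21_{\eta_x\neq\eta_y}+o(1)$. Here the slots containing
a hop or a charge give an error $O(\eps^{1/2})$. This proves (\ref{expl}).
\end{proof}

\subsection{Lemma Four}\label{sec:four}

For each site $y$ we divide the time circle into \emph{windows} of three
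consecutive slabs. They are centered at the slabs whose number is congruent to the
first coordinate of $y$ modulo $3$. The \emph{events} at $y$ are the hops from or
to $y$ and the charges at $y$, a charge being dated by its slot.

Let $i,j$ be blocks that are equal or have a common face. A hop from $x$ to $y$ has
\emph{type $(i,j)$} if $x$ and the date of the hop belong to $i$, if $y$ is in the
cube of $j$, if the window of $y$ containing the date is centered at the slab of
$j$, and if the hop is the only event at $y$ in that window. A hop has at most one
type. Let $N_{ij}$ be the number of hops of type $(i,j)$, and put
$$
N_i=\min_jN_{ij}\,,\qquad N_0=\ell^{d/2}\,.
$$

We next describe what is needed from the potential. Let $\lambda,\Delta$ solve
(\ref{gap}), and define
$$
e_n=\tfrac14+\lambda^2+\half\E|\xi_x|\,,\qquad
e_s=\tfrac14+\lambda^2-\Delta^2+\half\E\,\cE_x\,.
$$
Since $|\xi_x|<\cE_x$, the first equation in (\ref{gap}) gives
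$$
g=e_s-e_n=\Delta^2\Big(\E\frac2{\cE_x+|\xi_x|}-1\Big)>0\,.
$$
Given a cube, let $V$ be the union of the cubes within distance $K$ of it. The cube
is \emph{typical} if
\begin{equation}\label{T1}
\sum_{\text{bonds touching }V}J_{xy}1_{\eta_x\neq\eta_y}
+\sum_{x\in V}\mu_x(\eta_x-\half)\leq(e_n+g/8)|V|
\end{equation}
for all $\eta\in\{0,1\}^\Lambda$, and if the Hamiltonian of hard core bosons
\begin{equation}\label{T2}
-\sum_{\text{bonds in }V}J_{xy}\big[b_x^\dagger b_y+b_y^\dagger b_x+(n_x-n_y)^2\big]
-\sum_{x\in V}\mu_x(n_x-\half)
\end{equation}
has ground state energy at most $-(e_s-g/8)|V|$. This depends only on the $\mu_x$
in $V$.

We fix $K$ so large that a cube is typical with probability tending to one as
$\ell\to\infty$. To see that this is possible, put $m_x=\eta_x-\half$, so that
$1_{\eta_x\neq\eta_y}=\half-2m_xm_y$. The matrix $J+R^{-d}$ is positive
semidefinite and has row sums one. Testing it with $(m-\lambda)1_V$ shows that the
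left side of (\ref{T1}) is at most
$\sum_{x\in V}(\frac14+\lambda^2+\half|\xi_x|)+C|V|(K^{-1}+R^{-d})$, with $C$
independent of $K$. In (\ref{T2}) we use the product state with
$\langle b_x\rangle=\Delta/\cE_x$ and $\langle n_x\rangle-\half=\xi_x/(2\cE_x)$. By
(\ref{gap}), these quantities have means $\Delta$ and $\lambda$. The law of large
numbers now gives (\ref{T1}), and shows that the energy per site of the product
state tends to $-e_s$, up to an error of order $1/K$.

We \emph{mark} a block $i$ if it is free, its cube is typical, and $N_i\leq2N_0$.

\begin{lem}\label{lem4}
The marked blocks are $p$-rare, where $p$ can be made arbitrarily small by choosing
$\tau$ small, then $\ell$ large, and then $\eps$ small.
\end{lem}

\begin{proof}
Let $S$ be a set of blocks with typical cubes, at mutual distances greater than
$100r_0$. In all events below it is understood that these blocks are free. For
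$i\in S$, let $V$ be as above, and let $T$ be the union of the seven slabs centered
at that of $i$.

\emph{Step 1: There are many hops.} Consider the event that for each $i\in S$ at
most $c_1|V||T|$ hops dated in $T$ touch $V$. During each $T$, multiply by $\theta$
the hopping on the bonds touching $V$ and the $\mu_x$ in $V$. By (\ref{ratio}) and
(\ref{T1}), on our event each of these changes multiplies $w$ by at least
$$
\theta^4\exp\big(-|V||T|\,[\,2c_1\log(1/\theta)+e_n+g/8+C\theta\,]-o(1)\big)\,.
$$
The factor $\theta^4$ accounts for hops at the ends of $T$. The constant $C$
depends only on the law of $\mu_x$.

We bound the total weight after the changes by (\ref{holder}). At a given time the
Hamiltonian is $\theta H+(1-\theta)H'$. Here $H'$ has no hopping touching the sets
$V$ that are active at this time, and no potential in them. Let $Z'$ be the
partition function of the complement of these sets, and let $E_V$ be the ground
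state energy of $H$ restricted to $V$. Then
$$
\Tr e^{-\beta H'}\leq Z'\prod_V4^{|V|}\,,\qquad Z\geq Z'\prod_Ve^{-\beta E_V}\,,
$$
the latter by the Peierls--Bogoliubov inequality. By second order degenerate
perturbation theory on the finite set $V$, $E_V$ converges to the ground state
energy of (\ref{T2}) as $\eps\to0$, uniformly in the $\mu_x$. So
$E_V\leq-(e_s-g/4)|V|$. Since $\log\Tr e^{-\beta H}$ is convex in $H$, the total
weight after the changes is at most
$$
\exp\big(-|S||V||T|\,[\,(1-\theta)(e_s-g/4)-\beta^{-1}\log4\,]\big)\,.
$$
We fix $\theta$ small, $\beta_0$ large, and then $c_1$ small. For large $\ell$ the
probability of our event is then at most $\exp(-g|S||V||T|/4)$.

\emph{Step 2: There are not too many hops.} Prescribe oriented bonds and dates, at
most two of them within distance $20r_0$ of each $i\in S$ and none elsewhere. We
claim that hops occur at all of them with probability at most
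$\prod(CJ_{xy}\eps)$.

Indeed, a hop from $x$ to $y$ can be replaced by a sink at $x$ and a source at $y$,
placed at any two Poisson points of its slot. This is a local change. By
(\ref{ratio}), the old weight is at most $Cw_0$ times the new one. We average over
the at least $(\nu\eps/2)^2$ placements, and sum over the cells of the hop using
(\ref{Y}). By (\ref{two}) and the remark following it, summing over the resulting
records gives a factor of at most $(\nu\eps)^2$ per hop. This proves the claim.

Let $X_i$ be the number of hops dated within one slab of $T$ that touch the cubes
within distance $15r_0$ of $i$. Let $Y_i$ be the number of pairs of hops dated in
$T$ that have a site in common, one of them touching $V$. By the claim, the
expectations of $\prod_SX_i$ and $\prod_SY_i$ are at most $(C\tau\ell^d)^{|S|}$ and
$(C\tau^2\ell^d)^{|S|}$. By Markov's inequality, the events $X_i>\ell^d/20$ and
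$Y_i>c_1|V||T|/4$ satisfy the bound $(C\tau)^{|S|}$.

\emph{Step 3: All types occur.} It remains to treat the case in which, for each
$i\in S$, none of the three events of Steps 1 and 2 occurs but $N_{ij}\leq2N_0$ for
some $j$. We may fix $j$ for each $i$. There are at least $c\tau\ell^d$ \emph{lone}
hops touching $V$, that is, hops dated in $T$ whose two sites have no other event
in $T$. Moreover, each nearby cube contains at least $\ell^d/5$ \emph{idle} sites,
with no event in $T$, in each residue class of the first coordinate modulo $3$.

Replace a lone hop from $x$ to $y$ by a chain of hops
$x\to x_1\to\dots\to x_m\to y$ through distinct idle sites, with $m\leq C$.
Consecutive sites are taken in equal or face-adjacent cubes. One
\emph{central} hop $x_q\to x_{q+1}$ leads from the cube of $i$ to that of $j$. It
is dated in the slab of $i$, and $x_{q+1}$ has a window centered at the slab of
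$j$.

An idle site with $\eta=0$ has to be entered before it is left, and one with
$\eta=1$ has to be left before it is entered. We can meet these constraints by
dating the part of the chain before the central hop entirely in the first or
entirely in the last slab of $T$, and likewise the part after it. The admissible
dates fill a volume of at least $c_\tau$. Since $X_i\leq\ell^d/20$, the separation
condition in (R2) excludes only a volume $o(1)$. The central hop has type $(i,j)$.

The replacement $\omega\mapsto\omega'$ is a local change that alters $\eta$ at
boundedly many sites. By (\ref{ratio}),
$$
w(\omega)\prod w_0(\text{new hops})\leq C\,w(\omega')\,w_0(\text{old hop})\,.
$$
We sum this over all replacements. For a given lone hop, the choice of the sites
gives a factor $c\ell^{dm}$, and by (\ref{Y}) the choice of the dates and cells
gives $c_\tau\ell^{-d(m+1)}$. So for fixed $\omega$ the left side sums to at least
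$c_\tau w(\omega)$.

A given $\omega'$ has at most $2N_0+1$ hops of type $(i,j)$. The central hop
determines the chain, which is its connected component among the hops dated in
$T$. The weights $w_0$ of the possible old hops sum to at most $C\ell^{-d}$. So for
fixed $\omega'$ the right side sums to at most $CN_0\ell^{-d}w(\omega')$. Making
the replacements at all $i\in S$ simultaneously, we obtain the bound
$(C_\tau\ell^{-d/2})^{|S|}$ for the probability.
\end{proof}

\subsection{Lemma Five}

The last lemma is purely combinatorial. Let $\cU=\{1,\dots,M^n\}^3$. The
\emph{boxes of level $j$} are the cubes of side $M^j$ in the standard partition of
$\cU$. Each box of level $j\geq1$ has $M^3$ \emph{children}. Given
$\chi:\cU\to[0,1]$, we call a point \emph{perfect} if $\chi=1$ there, and a larger
box perfect if all but at most $M^2/200$ of its children are perfect. For two
paths put
$$
Q(\gamma,\gamma')=\sum_{u\in\gamma,\,u'\in\gamma'}e^{-\sqrt{|u-u'|}}\,.
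$$

\begin{lem}\label{lem5}
For large $M$ there are $\kappa_0>0$ and $C$, independent of $n$, with the
following property. For $i\neq i'$ in $\cU$ there is a finite set of
\emph{itineraries} $\pi$, each of which determines a self-avoiding nearest neighbor
path $\gamma(\pi)$ from $i$ to $i'$. For each $\chi$ there is a measure $\sP_\chi$
of mass at most one on this set, such that:
\begin{itemize}
\item[(a)] If $\sP_\chi(\pi)>0$, then $\chi>0$ on $\gamma(\pi)$.
\item[(b)] The mass is one if all children of all boxes containing $i$ or $i'$ are
perfect.
\item[(c)] Let $\sP_\chi(\pi|\pi')$ be the supremum of $\sP_{\chi'}(\pi)$ over all
$\chi'$ with $|\chi'-\chi|\leq\kappa_01_{\gamma(\pi')}$. Then
$$
\sum_{\pi,\pi'}\sP_\chi(\pi|\pi')\,\sP_\chi(\pi'|\pi)\,
e^{\kappa_0Q(\gamma(\pi),\gamma(\pi'))}\leq C\,.
$$
\end{itemize}
\end{lem}

\begin{proof}
In this proof $C$ is an absolute constant, and $C_M$ depends on $M$. For children
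$p,q$ of a box, the \emph{route} from $p$ to $q$ changes the three coordinates one
after the other. If $p$ is regarded as a member of a face, the route starts with
the coordinate normal to that face. It contains at most $3M$ children. If $p$ is
uniform in a face and $q$ is uniform in the box, then it contains a given child
with probability at most $3/M^2$.

Let $\varphi$ be zero on $[0,3/4]$, one on $[7/8,1]$, and linear in between.
Starting from $\chi_0=\chi$, define for a box $Y$ of level $j$
$$
W(p,q)=\prod_{\rm route}\chi_{j-1}\,,\qquad
f(p)=\varphi\big({\rm avg}_q\,W(p,q)\big)\,,\qquad
\chi_j(Y)=\prod_{\rm faces}\varphi\big({\rm avg}_p\,f(p)\big)\,.
$$
Since $1-\varphi(s)\leq8(1-s)$ and $24/200<1/8$, induction shows that $\chi_j=1$ on
perfect boxes.

We build self-avoiding paths $\gamma_j$ of boxes of level $j$, starting from
$\gamma_n=(\cU)$. Given $\gamma_j$, we choose for each pair of consecutive boxes a
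\emph{gate}, that is, a pair $(p,p')$ of children facing each other across the
common face. Its density relative to the uniform law is
$f(p)f(p')/\max\{\half,{\rm avg}\,ff'\}$. Each box of $\gamma_j$ now has an entry
$p_1$ and an exit $p_2$. In the two \emph{end boxes} the children containing $i$
and $i'$ take the place of the missing ones. In each box we then choose a
\emph{center} $q$, with density
$$
W(p_1,q)W(p_2,q)\big/\max\{\half,{\rm avg}_q\,W(p_1,q)W(p_2,q)\}\,.
$$
We join the routes from the entries and exits to the centers, and erase loops. The
result is $\gamma_{j-1}$. An itinerary is the list of all these choices, and
$\gamma(\pi)=\gamma_0$.

For an itinerary of positive weight, $\chi_j>0$ along $\gamma_j$ for all $j<n$.
This gives (a). In the situation of (b), the inequality $ss'\geq s+s'-1$ shows that
all averages in the denominators are at least $\half$. So all the densities are
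normalized, and (b) follows.

For (c), let $\chi'$ be an admissible perturbation along $\pi'$. Then
$\chi'_j=\chi_j$ outside $\gamma_j'$. A box contains at most $6M$ members of
$\gamma'_{j-1}$, and changing $\chi_{j-1}$ at one child by $\delta$ changes
$\chi_j$ by at most $C\delta/M^2$. For large $M$ it follows that
$|\chi_j'-\chi_j|\leq2^{-j}\kappa_0$. Hence the densities used to refine $\gamma_j$
change only for gates and centers belonging to boxes of $\gamma'_j$, and by at most
$C_M2^{-j}\kappa_0$.

Let $O_j$ be the number of boxes of $\gamma_j$ within distance one of $\gamma'_j$,
in units of $M^j$. We add a constant to each density for $\chi$ so as to normalize
it. Where a perturbation is possible, we add $C_M2^{-j}\kappa_0$ more and normalize
again. This bounds $\sP_\chi(\pi|\pi')\sP_\chi(\pi'|\pi)$ by
$\exp(C_M\kappa_0\sum_j2^{-j}O_j)$ times a probability law. Under this law, and
given the choices at the higher levels, the two refinements of $\gamma_j$ and
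$\gamma_j'$ are independent. Their gates are independent, their centers are
independent given the gates, and all densities are at most $3$.

Two points at distance at most $M^j$ lie in equal or adjacent boxes of level $j$.
Sorting the pairs in $Q$ by their distance gives $Q\leq C_M\sum_j2^{-j}O_j$. It
therefore remains to bound the expectation of $\exp(C_M\kappa_0\sum_j2^{-j}O_j)$.

Given the higher levels, $O_{j-1}\leq\sum_YX_Y$. The sum runs over the boxes
counted in $O_j$, and $X_Y\leq6M$ is the number of children on the first pair of
routes in $Y$ that are within distance one of the routes of the second path. If $Y$
is not within distance one of an end box, the expectation of $X_Y$ is at most
$6M\cdot C/M^2$. The $X_Y$ for boxes at mutual distances greater than $4$ are
independent. By H\"older's inequality over the residue classes modulo $5$,
$$
\E\big[e^{sO_{j-1}}\,\big|\,\text{higher levels}\big]\leq\exp\big(CsO_j/M+CMs\big)
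\qquad\text{for }0\leq s\leq(CM)^{-1}.
$$
Take $M\geq4C$ and $\kappa_0$ small, and integrate out the levels $0,1,\dots$ in
turn. The coefficient of $O_j$ stays below $2C_M\kappa_02^{-j}$, so the terms
$CMs$ have a bounded sum. Since $O_n=1$, this proves (c).
\end{proof}

\section{Proof of Theorem~\ref{thm1}}

Let $n$ be maximal with $M^n\leq L/(2\ell)$. We identify $\cU$ with a
three-dimensional box of blocks. For $d=3$ it lies in a single slab. For $d=2$ its
third direction is time, which is possible because $\beta\geq L$. For a record
$\omega$ define
$$
\chi_\omega(i)=1_{i\text{ is free}}\cdot\min\big\{1,(N_i/N_0-1)_+\big\}\,.
$$

\medskip\noindent\emph{Choice of the endpoints.}
The potential does not depend on time, so we treat it separately. Call a cube
\emph{$0$-atypical} if it is not typical. Call it \emph{$(k+1)$-atypical} if within
distance $r_{k+1}$ there are two $k$-atypical cubes more than $5r_k$ apart. The
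induction in Lemma~\ref{lem2}(a), without resonances, shows that a cube is
$k$-atypical with probability at most $r_k^{-20}$ with respect to the potential.

A cube is \emph{good} if for every $k$ there is no $k$-atypical cube within
distance $200r_{k+1}$. The condition for a given $k$ fails with probability at most
$Cr_k^{-10}$, and it has finite range. We apply the law of large numbers to the
first few $k$ and Markov's inequality to the others. It follows that, with
probability tending to one as $L\to\infty$, at least half of the cubes in the
spatial projection of $\cU$ are good. We fix such a potential, and two different
blocks $i,i'\in\cU$ in the same slab whose cubes are good.

By Lemmas~\ref{lem2}(a) and~\ref{lem4}, with $\PP$-probability at least $\half$
there is, for every $k$, no $k$-bad$^*$ block within distance $200r_{k+1}$ of $i$
or $i'$. We claim that on this event $\sP_{\chi_\omega}$ has mass one.

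Call a box of side $r_k$ \emph{clean} if no $k$-bad$^*$ block and no $k$-atypical
cube lies within distance $200r_k$ of it, and no $k'$-bad block with $k'>k$ lies
within distance $100r_{k'}$. In a clean box of side $r_0$ all blocks are free and
unmarked and have typical cubes, so $\chi_\omega=1$ there. Consider a clean box of
side $r_{k+1}$. The $k$-bad$^*$ blocks near it are within $5r_k$ of each other, and
so are the $k$-atypical cubes. Hence at most $500^3(1+M)\leq M^2/200$ of its
children are not clean; the factor $M$ accounts for the time direction. By
induction, clean boxes are perfect. On our event the boxes of side $r_0$ containing
$i$ or $i'$ are clean, and so are all children of the larger boxes containing them.
The claim follows from Lemma~\ref{lem5}(b).

\medskip\noindent\emph{Adding a current.}
To \emph{open} a hop from $x$ to $y$ that has a type means to replace it by a sink
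at $x$ and a source at $y$. The sink is put at the first Poisson point of the slot
of the hop. The source is put at the first Poisson point of the middle slab of the
window of $y$. \emph{Closing} is the reverse operation. It joins such a sink and
such a source by a hop dated in the slot of the sink, for some choice of the two
cells.

These operations create no new dates of departures, so they preserve (R2). Near
free blocks they are therefore local changes. They do not affect the types of the
other hops. By (\ref{ratio}) they multiply $w$ by $w_0^{\mp1}$, up to a factor
bounded above and below independently of $\ell$ and $\eps$.

Consider two such operations, at blocks $u$ and $u'$, that involve different hops
and charges. Performing the second one changes the logarithm of the factor produced
by the first one by at most
\begin{equation}\label{mixed}
\kappa\,e^{-\sqrt{|u-u'|}}\,,
\end{equation}
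where $\kappa$ is arbitrarily small for large $\ell$ and small $\eps$. For
$|u-u'|\geq4r_0$ this follows from (\ref{far}). Otherwise it follows from
(\ref{ratio}). The terms $\log w_0$ cancel, and since each operation changes $\eta$
at two sites only, the mixed term in $\Phi$ is at most $C\ell^{-d}$.

Given a record $\omega_1$ without charges, we choose a random \emph{string}
$\Gamma$ as follows.
\begin{enumerate}
\item Choose $\pi$ according to $\sP_{\chi_{\omega_1}}$, and let
$\gamma(\pi)=(i_0,\dots,i_m)$, with $i_0=i$ and $i_m=i'$.
\item For $0\leq k\leq m$, choose a hop $\alpha_k$ of type $(i_k,i_k)$ uniformly at
random, and open it.
\item For $1\leq k\leq m$, close the sink of $\alpha_{k-1}$ with the source of
$\alpha_k$. Choose the cells of the new hop $e_k$ with probability proportional to
$w_0$.
\end{enumerate}
Step 3 is possible. The date of $\alpha_{k-1}$ lies in the window of the source of
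$\alpha_k$, and this window contains no other event. In particular the two sites
are different, and they lie in equal or face-adjacent cubes. The hop $e_k$ has type
$(i_{k-1},i_k)$. The resulting record $\omega$ has one source, in $i$, and one sink,
in $i'$. By Lemma~\ref{lem3}, it has the same free blocks as $\omega_1$, and
$w(\omega)>0$ if $w(\omega_1)>0$.

Let $p(\Gamma|\omega_1)$ be the weight of the string. Let $q(\omega)$ be the sum of
$w(\omega_1)p(\Gamma|\omega_1)$ over all pairs $(\omega_1,\Gamma)$ that lead to
$\omega$. We have seen that $\int q\,d\omega\geq\half$. We will show that
\begin{equation}\label{second}
\int\frac{q(\omega)^2}{w(\omega)}\,d\omega\leq C_*\,,
\end{equation}
where $C_*$ may depend on $\tau,\ell,\eps$, but not on $L$, $\beta$, $i$, $i'$ or
the potential.

\medskip\noindent\emph{The second moment.}
The left side of (\ref{second}) is a sum over pairs $(\omega_1,\Gamma)$ and
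$(\omega_2,\Gamma')$ that lead to the same $\omega$, with weights
\begin{equation}\label{pair}
p(\Gamma|\omega_1)\,p(\Gamma'|\omega_2)\,\frac{w(\omega_1)w(\omega_2)}{w(\omega)}\,.
\end{equation}
We denote the data of $\Gamma'$ by primes.

We first reduce to the case in which no $e_k'$ is one of the hops $e_1,\dots,e_m$.
Fix $\omega_1$, $\Gamma$ and $\pi'$. Then $\omega_2$ and $\Gamma'$ are specified by
choosing for each $k$ a hop $e_k'$ of $\omega$ of type $(i'_{k-1},i'_k)$, and by
choosing the cells of the $\alpha'_k$. The numbers $N_{ij}(\omega_2)$, and hence
$\sP_{\chi_{\omega_2}}(\pi')$, do not depend on these choices. If this weight is
positive, then all choices are possible, and there are at least $N_0$ candidates
for each $e_k'$.

Regard (\ref{pair}) as a measure on these choices, and condition on everything
except $e_k'$ and the cells of $\alpha'_{k-1}$ and $\alpha'_k$. Passing from one
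candidate to another changes $\omega_2$ by six openings and closings. The factor
$w_0(e_k')$ in $p(\Gamma'|\omega_2)$ cancels the corresponding factor
$1/w_0(e_k')$ in $w(\omega_2)/w(\omega)$. By (\ref{Y}), the sums over cells and the
normalizations of the cell probabilities are all comparable to $\eps\ell^{-d}$. So
all candidates have comparable conditional probabilities.

At most one candidate belongs to $\Gamma$, and this requires $i'_{k-1}\in\gamma$.
By successive conditioning, the choices without a common hop carry at least the
fraction $(1-C/N_0)^{|\gamma\cap\gamma'|}$ of the total weight. We may therefore
restrict the sum to these choices, at the cost of a factor
$\exp(CQ(\gamma,\gamma')/N_0)$.

Let $\omega_2^\circ$ be obtained from $\omega_2$ by opening $\alpha'_0$ and
$\alpha'_{m'}$. Then $w(\omega_2)\leq Cw(\omega_2^\circ)$. Starting from $\omega$,
we reach $\omega_1$ by opening the $e_k$ and closing the $\alpha_k$. We reach
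$\omega_2^\circ$ by opening the $e'_k$ and closing
$\alpha'_1,\dots,\alpha'_{m'-1}$. The two sequences involve different hops and
charges. Performing both of them gives a record $\omega_3$ with one sink, in $i$,
and one source, in $i'$. All departures that occur on the way have the site and the
date of a departure of $\omega_1$, so every step is a local change. Summing
(\ref{mixed}) over the pairs of steps, we obtain
\begin{equation}\label{four}
\frac{w(\omega_1)\,w(\omega_2)}{w(\omega)}\leq
C\,w(\omega_3)\,e^{C\kappa Q(\gamma,\gamma')}\,.
\end{equation}

The pair of strings can be recovered from $\omega_3$, the two itineraries, and the
following data: the hops $\alpha_0,\dots,\alpha_m$ and
$\alpha'_1,\dots,\alpha'_{m'-1}$, which are hops of $\omega_3$; the cells of the
$e_k$ and $e_k'$; and the cells of $\alpha'_0$ and $\alpha'_{m'}$. The last of
these give a factor that depends only on $\eps$. The probabilities of the cells of
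the $e_k$ and $e_k'$ sum to one.

The numbers $N_{uv}$ for $\omega_1$ differ from those for $\omega_3$ only if
$u\in\gamma'$, and by at most $2$. Those for $\omega_2$ differ from those for
$\omega_3$ only if $u\in\gamma$, again by at most $2$. Hence the sums over the
$\alpha_k$ and $\alpha'_k$ are cancelled by their normalizations, up to a factor
$\exp(CQ(\gamma,\gamma')/N_0)$. For the same reason, and because all these records
have the same free blocks, for large $\ell$ we have
$$
\sP_{\chi_{\omega_1}}(\pi)\leq\sP_{\chi_{\omega_3}}(\pi|\pi')\,,\qquad
\sP_{\chi_{\omega_2}}(\pi')\leq\sP_{\chi_{\omega_3}}(\pi'|\pi)\,.
$$
We choose $\ell$ and $\eps$ such that $C\kappa+C/N_0\leq\kappa_0$. By
Lemma~\ref{lem5}(c), the sum over $\pi$ and $\pi'$ is then bounded uniformly in
$\omega_3$. By (\ref{two}), the total weight of the records $\omega_3$ is at most
$(\nu\tau\ell^d)^2$. This proves (\ref{second}).

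\medskip\noindent\emph{Conclusion.}
By Schwarz's inequality and (\ref{second}), the records with one source in $i$ and
one sink in $i'$ have total weight at least $1/(4C_*)$. By (\ref{two}),
$$
\int_{(x,s)\in i}\int_{(y,s')\in i'}
\big\langle\mathcal T\,b_x^\dagger(s)b_y(s')\big\rangle_\beta\geq\frac1{4C_*\nu^2}\,.
$$
We sum this over the pairs of blocks with good cubes in one slab of $\cU$. There
are at least $c(L/\ell)^{2d}$ such pairs, and the terms for all other pairs of
cubes in $\Lambda$ are nonnegative.

Put $b=\sum_{x\in\Lambda}b_x$. The function
$\langle\mathcal T\,b^\dagger(s)b(s')\rangle_\beta$ is convex in
$s-s'\in(0,\beta)$, so it is bounded by the larger of
$\langle b^\dagger b\rangle_\beta$ and $\langle bb^\dagger\rangle_\beta$. Since
$bb^\dagger\leq b^\dagger b+|\Lambda|$, we arrive at
$$
\langle b^\dagger b\rangle_\beta\geq c\,|\Lambda|^2-|\Lambda|\,,
$$
with $c>0$ independent of $L$ and $\beta$. The set of potentials for which this has
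been proved does not depend on $\beta$, so we may also let $\beta\to\infty$. For
large $L$ we obtain (\ref{odlro}), and Theorem~\ref{thm1} follows. \qed

\end{document}
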